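\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\pf}{\noindent {\it Proof:} }
\newcommand{\bbox}{\hfill $\Box$\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\br}{{\bf r}}
\newcommand{\bc}{{\bf c}}
\newcommand{\be}{{\bf e}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\Var}{{\rm Var}}

\begin{document}
\title{\bf\Large Adding one ball, log concave weights and rapid mixing for contingency tables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $2\times 2$ heat-bath chain on $m\times n$ contingency tables has relaxation time $O((mn)^8)$ for every choice of margins. It therefore mixes in time polynomial in $m$, $n$ and the logarithm of the table total $N$, which was previously known when the number of rows is bounded. The Diaconis--Gangolli walk has relaxation time at most $4m^2n^2N^2$. Both results come from a variance inequality for occupancy models with log concave weights, proved by using twice the coupling that biases such a model by adding a single ball.
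\end{abstract}

\section{Introduction}

A {\em table} is an $m\times n$ matrix of nonnegative integers, where $m,n\ge2$. We view it as an occupancy model in which $x_\alpha$ counts the balls in the cell $\alpha=(i,j)\in[m]\times[n]$. Given row sums $\br=(r_i)_{i\in[m]}$ and column sums $\bc=(c_j)_{j\in[n]}$ with common total $N$, the set of {\em contingency tables} with these margins is
\[
\Omega=\Omega(\br,\bc)=\Big\{x:\ \sum_j x_{ij}=r_i \mbox{ for all } i,\quad \sum_i x_{ij}=c_j \mbox{ for all } j\Big\}.
\]
Uniform samples from $\Omega$ are needed for the conditional volume test of Diaconis and Efron \cite{DE85}; see \cite{DG95} for a survey.

Two Markov chains are standard for this task. A {\em block} $\beta=\{i,h\}\times\{j,l\}$ consists of the four cells in two given rows and two given columns. There are $B=\binom m2\binom n2$ blocks. With $E_{ij}$ the table having one ball, in cell $(i,j)$, adding
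\[
v_\beta=\pm(E_{ij}+E_{hl}-E_{il}-E_{hj})
\]
preserves the margins. The {\em Diaconis--Gangolli walk} \cite{DG95} picks a block and a sign uniformly, and makes this move unless an entry would become negative. The {\em heat-bath chain} of Dyer and Greenhill \cite{DG00} picks a block uniformly, and replaces $x$ by a uniform point of the {\em line} $(x+\mathbb{Z}v_\beta)\cap\Omega$.

For a chain $P$ reversible with respect to $\pi$, the relaxation time $\tau$ is the least constant such that
\begin{equation}\label{def:tau}
\Var_\pi f\le \frac{\tau}{2}\sum_{x,x'}\pi(x)P(x,x')(f(x)-f(x'))^2\quad\mbox{for all $f$.}
\end{equation}
If $P$ has no negative eigenvalues, then from any initial state it is within total variation distance $\eta$ of $\pi$ after $\lceil\tau\log(1/(\eta\min_x\pi(x)))\rceil$ steps \cite[Theorem 12.4]{LP17}. This applies to the heat-bath chain, which is an average of orthogonal projections, and to the lazy version of the walk.

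Dyer and Greenhill proved that the heat-bath chain mixes in time polynomial in $n$ and $\log N$ when $m=2$. Cryan, Dyer, Goldberg, Jerrum and Martin \cite{CDGJM} extended this to each fixed $m$. Whether the chain mixes rapidly when both dimensions grow has, to our knowledge, remained open, and the same is true of the walk even when a polynomial in $N$ is allowed. We answer both questions. Our main result, Theorem \ref{thm:hb}, is that for all margins the heat-bath chain satisfies
\[
\tau\le 3\cdot10^5\,(mn)^8.
\]
As $|\Omega|\le (N+1)^{mn}$, it is within $\eta$ of uniform after $O\big((mn)^8(mn\log (N+1)+\log(1/\eta))\big)$ steps. We also prove the following.
\begin{enumerate}
\item The walk satisfies $\tau\le 4m^2n^2N^2$. A similar bound holds for its Metropolis version when the cells carry log concave weights, which may differ from cell to cell (Theorem \ref{thm:walk}).
\item At the cost of a larger polynomial in $m$ and $n$, the total $N$ in the bound for the uniform walk can be replaced by the smaller of the second largest row sum and the second largest column sum (Theorem \ref{thm:scaled}).
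\end{enumerate}

One step of our argument resembles the idea of Bartroff, Goldstein and I\c{s}lak \cite{BGI} that an occupancy model with log concave counts can be biased by adding a bounded number of balls, and that this controls its fluctuations. Lemma 2.1 of \cite{BGI} shows that for a log concave count $M$ one passes from the law of $M$ given $M\ge d$ to its law given $M\ge d+1$ by adding at most one ball. That work uses the lemma to build bounded size biased couplings, and so to prove concentration for threshold counts. For geometric $M$ the ball is added with probability one, and this survives conditioning on the margins: a uniform table conditioned on $X_\alpha\ge1$ is a uniform table with smaller margins, plus one ball in cell $\alpha$.

To treat all functions of the table, as \eqref{def:tau} requires, we use a related coupling in which the ball is always added and the bias is adapted to the weights. We apply it twice, and use log concavity to compare the two-ball bias with the product of the one-ball biases. The resulting computation is a Bochner identity of the kind introduced for particle systems by Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. The main point is that the column constraints can themselves be imposed by log concave weights. A ball may then be added anywhere in its row, and the extra terms produced by the columns are squares.

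Section \ref{sec:general} proves the variance inequality, and Section \ref{sec:app} applies it to the two chains. Section \ref{sec:comp} compares the results and the method with earlier work. Appendix \ref{sec:count} records the consequence for approximate counting.

\section{Couplings and variance bounds under log concavity}\label{sec:general}

Write $x_{+j}=\sum_i x_{ij}$, and let $\be_i$ denote a standard unit vector. Let $\cT(\br)$ be the set of tables with row sums $\br$ and arbitrary column sums. A set of tables with a negative prescribed margin is empty.

\begin{definition}
For a positive sequence $w(0),w(1),\ldots$ put $g(t)=w(t-1)/w(t)$ for $t\ge1$ and $g(t)=0$ for $t\le0$. For $\delta\ge0$ we call $w$ {\em $\delta$-LC} if $g(t+1)-g(t)\ge\delta$ for all $t\ge0$.
\end{definition}
Thus $0$-LC means log concave (LC). The Poisson weights $1/t!$ have $g(t)=t$ and are $1$-LC.

In this section each cell $\alpha$ carries a $\delta_\alpha$-LC weight $w_\alpha$ with ratio function $g_\alpha$, where $\delta_\alpha>0$. Each column $j$ carries a weight $\psi_j:\mathbb{Z}\to(0,\infty)$ such that, for some $\lambda>0$,
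\begin{equation}\label{col.LC}
G_j(t)=\psi_j(t-1)/\psi_j(t)\quad\mbox{is nondecreasing in $t$ and at least $\lambda$.}
\end{equation}
For a table $x$ set
\[
w(x)=\prod_\alpha w_\alpha(x_\alpha)\quad\mbox{and}\quad W(x)=w(x)\prod_j\psi_j(x_{+j}),
\]
and let $W$ vanish on matrices with a negative entry. For $\alpha=(i,j)$ define
\[
\rho_\alpha(x)=\frac{W(x-E_\alpha)}{W(x)}=g_\alpha(x_\alpha)G_j(x_{+j}).
\]

\begin{lemma}\label{lem:one}
For $\alpha=(i,j)$ and every function $\phi$ on $\cT(\br)$,
\[
\sum_{x\in\cT(\br)}W(x)\rho_\alpha(x)\phi(x)=\sum_{y\in\cT(\br-\be_i)}W(y)\phi(y+E_\alpha).
\]
\end{lemma}

\pf The terms with $x_\alpha=0$ vanish. In the others substitute $y=x-E_\alpha$. \bbox

So if $X$ and $Y$ have laws proportional to $W$ on $\cT(\br)$ and $\cT(\br-\be_i)$, then $Y+E_\alpha$ has the law of $X$ biased by $\rho_\alpha$. Without column weights this is size biasing of $X_\alpha$ when $w_\alpha$ is Poisson. The same identity for constant $w_\alpha$ is conditioning on the threshold event $X_\alpha\ge1$.

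Adding two balls corresponds to the bias $W(x-E_\alpha-E_{\alpha'})/W(x)$. By log concavity this is at most $\rho_\alpha\rho_{\alpha'}$. The next lemma shows that the comparison also holds between quadratic forms.

\begin{lemma}\label{lem:two}
For every table $x$ and all real numbers $(\xi_\alpha)$,
\[
\Big(\sum_\alpha\rho_\alpha(x)\xi_\alpha\Big)^2-\sum_{\alpha,\alpha'}\frac{W(x-E_\alpha-E_{\alpha'})}{W(x)}\,\xi_\alpha\xi_{\alpha'}\ \ge\ \lambda\sum_\alpha\delta_\alpha\rho_\alpha(x)\xi_\alpha^2 .
\]
\end{lemma}

\pf If $\alpha$ and $\alpha'$ lie in different columns, the ratio in the second sum equals $\rho_\alpha(x)\rho_{\alpha'}(x)$, so such pairs cancel. Fix a column $j$ and abbreviate
\[
G=G_j(x_{+j}),\quad G^-=G_j(x_{+j}-1),\quad g_\alpha=g_\alpha(x_\alpha),\quad g_\alpha^-=g_\alpha(x_\alpha-1).
\]
For cells of this column the ratio is $g_\alpha g_{\alpha'}GG^-$ if $\alpha\ne\alpha'$, and $g_\alpha g_\alpha^-GG^-$ if $\alpha=\alpha'$. The column therefore contributes
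\[
G(G-G^-)\Big(\sum_{\alpha}g_\alpha\xi_\alpha\Big)^2+GG^-\sum_{\alpha}g_\alpha(g_\alpha-g_\alpha^-)\xi_\alpha^2
\]
to the left side, the sums running over its cells. The first term is nonnegative by \eqref{col.LC}. In the second, $G^-\ge\lambda$ and $g_\alpha(g_\alpha-g^-_\alpha)\ge\delta_\alpha g_\alpha$, while $Gg_\alpha=\rho_\alpha(x)$. \bbox

For a function $F$ on $\cT(\br)$ and $y\in\cT(\br-\be_i)$, we measure how $F$ depends on the position of a ball added to row $i$ by
\[
\Gamma_iF(y)=\min_{t\in\mathbb{R}}\sum_{j}\delta_{ij}^{-1}\big(F(y+E_{ij})-t\big)^2 .
\]

\begin{proposition}\label{prop:soft}
For every function $F$ on $\cT(\br)$,
\[
\lambda\min_{a\in\mathbb{R}}\sum_{x\in\cT(\br)}W(x)(F(x)-a)^2\ \le\ \cQ(F):=\sum_i\sum_{y\in\cT(\br-\be_i)}W(y)\,\Gamma_iF(y).
\]
\end{proposition}

\pf Put $p_{ij}=\delta_{ij}^{-1}/\sum_l\delta_{il}^{-1}$, and for $y\in\cT(\br-\be_i)$ let
\[
u_{ij}(y)=\delta_{ij}^{-1}\Big(F(y+E_{ij})-\sum_lp_{il}F(y+E_{il})\Big).
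\]
Let $u_{ij}$ vanish on matrices with a negative entry. Then
\[
\Gamma_iF(y)=\sum_j\delta_{ij}u_{ij}(y)^2\quad\mbox{and}\quad\sum_ju_{ij}(y)=0 .
\]
By the second identity and Lemma \ref{lem:one}, the symmetric bilinear form associated with $\cQ$ is
\[
\cQ(F,\phi)=\sum_{i,j}\sum_{y\in\cT(\br-\be_i)}W(y)u_{ij}(y)\phi(y+E_{ij})=\sum_{x\in\cT(\br)}W(x)\,HF(x)\,\phi(x),
\]
where $HF(x)=\sum_\alpha\rho_\alpha(x)u_\alpha(x-E_\alpha)$. Hence $H$ is self-adjoint and positive semidefinite on the finite dimensional space $L^2(\cT(\br),W)$. Its kernel consists of the constants, since moves of one ball within its row connect $\cT(\br)$.

Apply Lemma \ref{lem:two} with $\xi_\alpha=u_\alpha(x-E_\alpha)$, multiply by $W(x)$ and sum over $x$. Substituting $z=x-E_\alpha-E_{\alpha'}$ in the two-ball term gives
\begin{equation}\label{bochner}
\sum_xW(x)(HF(x))^2\ge\lambda\cQ(F)+\sum_{i,h}\ \sum_{z\in\cT(\br-\be_i-\be_h)}W(z)\sum_{j,l}u_{ij}(z+E_{hl})\,u_{hl}(z+E_{ij}).
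\end{equation}
Fix $i$, $h$ and $z$, where $i=h$ is allowed. Let $J$ and $L$ be independent with laws $(p_{ij})_j$ and $(p_{hl})_l$, and put $Z=F(z+E_{iJ}+E_{hL})$. The innermost sum in \eqref{bochner} is a positive multiple of
\[
\E\big[(Z-\E[Z|L])(Z-\E[Z|J])\big]=\E\big[(Z-\E[Z|J]-\E[Z|L]+\E Z)^2\big]\ge0 .
\]
The equality holds because the two conditional expectations are commuting orthogonal projections. Thus $\|HF\|^2\ge\lambda\langle HF,F\rangle$ for all $F$. Every nonzero eigenvalue of $H$ is therefore at least $\lambda$, which is the claim. \bbox

We now choose the column weights so as to fix the column sums. All our applications rest on the resulting inequality.

\begin{theorem}\label{thm:main}
Let $\br$ and $\bc$ be nonnegative integer vectors with common total $N\ge1$, and let each $w_\alpha$ be $\delta_\alpha$-LC with $\delta_\alpha>0$. Then every function $F$ on $\cT(\br)$ satisfies
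\begin{equation}\label{main.ineq}
\min_{a\in\mathbb{R}}\sum_{x\in\Omega(\br,\bc)}w(x)(F(x)-a)^2\ \le\ \sum_{i\in[m]}\sum_{k\in[n]}\ \sum_{y\in\Omega(\br-\be_i,\bc-\be_k)}w(y)\,\Gamma_iF(y).
\end{equation}
\end{theorem}

\pf For $0<\lambda<1$ take $\psi_j(t)=\lambda^{(c_j-t)_+}$. Then $G_j(t)=\lambda$ for $t\le c_j$ and $G_j(t)=1$ for $t>c_j$, so \eqref{col.LC} holds. Also $W=w$ on $\Omega(\br,\bc)$. By Proposition \ref{prop:soft}, the left side of \eqref{main.ineq} is at most
\[
\sum_i\sum_{y\in\cT(\br-\be_i)}\lambda^{d(y)-1}w(y)\,\Gamma_iF(y),\quad\mbox{where}\quad d(y)=\sum_j(c_j-y_{+j})_+ .
\]
Here $\sum_j(c_j-y_{+j})=1$. Hence $d(y)\ge1$, with equality exactly when $y$ has column sums $\bc-\be_k$ for some $k$. Let $\lambda\downarrow0$. \bbox

\section{Applications}\label{sec:app}

Two devices are needed to apply Theorem \ref{thm:main} to a function $f$ on $\Omega$. First, constant weights are not $\delta$-LC for any $\delta>0$, so we perturb them. For $0<\delta\le1$ let
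\begin{equation}\label{wdelta}
w^\delta(t)=\prod_{s=0}^{t-1}(1+\delta s)^{-1},\quad\mbox{so that}\quad \exp(-\delta t^2/2)\le w^\delta(t)\le1 .
\end{equation}
Its ratio function is $1+\delta(t-1)$ for $t\ge1$, so $w^\delta$ is $\delta$-LC.

Second, the right side of \eqref{main.ineq} involves tables with one ball too many in one column and one too few in another. We extend $f$ to these by moving a uniformly chosen ball out of the overfull column, so that its cell is a size biased pick. For columns $j\ne k$ and a table $z$ with $z_{+j}\ge1$, put
\[
T_{jk}\phi(z)=\sum_h\frac{z_{hj}}{z_{+j}}\,\phi(z-E_{hj}+E_{hk}).
\]
Here and below, terms with coefficient zero are omitted. Directly from the definition,
\begin{equation}\label{repair}
T_{jk}\phi(y+E_{ij})-\phi(y+E_{ik})=\sum_{h\ne i}\frac{y_{hj}}{y_{+j}+1}\Big(\phi(y+E_{ij}-E_{hj}+E_{hk})-\phi(y+E_{ik})\Big).
\end{equation}
The two tables in the term indexed by $h$ differ by a move on the block $\{i,h\}\times\{j,k\}$.

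\subsection{The Diaconis--Gangolli walk with log concave weights}

Let the $w_\alpha$ be positive LC sequences such that, for some $R\ge1$,
\begin{equation}\label{ratio}
R^{-1}\le w_\alpha(t-1)/w_\alpha(t)\le R\quad\mbox{for all $\alpha$ and $1\le t\le N$,}
\end{equation}
and let $\pi(x)\propto w(x)$ on $\Omega$. The uniform law has $R=1$. Other examples are the weights $\binom{t+\kappa-1}{t}$ with $\kappa\ge1$, for which $R=\kappa$, and the weights $p_\alpha^t/t!$ of the noncentral hypergeometric law. The {\em Metropolis walk} proposes a step $x\to x'$ of the Diaconis--Gangolli walk and accepts it with probability $\min\{1,\pi(x')/\pi(x)\}$.

\begin{theorem}\label{thm:walk}
For all nonnegative margins with total $N\ge1$, the Metropolis walk has $\tau\le4R^4m^2n^2N^2$. In particular the Diaconis--Gangolli walk has $\tau\le4m^2n^2N^2$.
\end{theorem}

Each move is proposed with probability $1/(2B)\ge2/(mn)^2$, so the theorem follows from the next lemma.

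\begin{lemma}\label{lem:walk}
With the sum running over unordered pairs in $\Omega$ that differ by one move,
\[
\Var_\pi f\le7R^4N^2\sum_{\{x,x'\}}\min\{\pi(x),\pi(x')\}\,(f(x)-f(x'))^2 .
\]
\end{lemma}

\pf Let $\delta=N^{-2}$ and $\widetilde w_\alpha=w_\alpha w^\delta$. The ratio function of $\widetilde w_\alpha$ is $g_\alpha(t)(1+\delta(t-1))$ for $t\ge1$. As $g_\alpha$ is nondecreasing and $g_\alpha(1)\ge1/R$, the weight $\widetilde w_\alpha$ is $(\delta/R)$-LC. By \eqref{wdelta}, $e^{-1/2}w\le\widetilde w\le w$ on tables with at most $N$ balls.

Define $F=f$ on $\Omega$, $F=T_{jk}f$ on $\Omega(\br,\bc+\be_j-\be_k)$ for $j\ne k$, and $F=0$ elsewhere. Apply Theorem \ref{thm:main} with the weights $\widetilde w_\alpha$. For $y\in\Omega(\br-\be_i,\bc-\be_k)$ put $x=y+E_{ik}$ and take $t=f(x)$ in $\Gamma_iF(y)$. By \eqref{repair} and Jensen's inequality,
\[
\Gamma_iF(y)\le RN^2\sum_{j\ne k}\ \sum_{h\ne i:\,y_{hj}\ge1}(f(x')-f(x))^2,\quad\mbox{where } x'=y+E_{ij}-E_{hj}+E_{hk}.
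\]
The tables $x$ and $x'$ arise from $y$ by one and three unit changes, so \eqref{ratio} gives $\widetilde w(y)\le R^3\min\{w(x),w(x')\}$. An unordered pair $\{x,x'\}$ occurs for four choices of $(i,k,y,j,h)$: we choose which of the two tables is $x$, and which of the two cells where it exceeds the other is $(i,k)$. Since $4e^{1/2}<7$, the lemma follows. \bbox

As a bound in terms of $m$, $n$ and $N$, the uniform case of Theorem \ref{thm:walk} is sharp up to a constant. Take $N$ even, two rows and two columns with sum $N/2$, and all other margins zero. The walk then runs on a path with $N/2+1$ points, and $\tau=B/(1-\cos(\pi/(N/2+1)))$.

\subsection{Margins of different sizes}

We next give each move a weight that matches the distance over which it can act. For a function $\phi$ whose domain is a set of tables with fixed margins, and a block $\beta=\{i,h\}\times\{j,l\}$, let
\[
D_\beta(\phi)=D_{ih}^{jl}(\phi)=\sum_{x}\big(\phi(x+v_\beta)-\phi(x)\big)^2 ,
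\]
summed over all $x$ such that $x$ and $x+v_\beta$ lie in the domain. This does not depend on the sign of $v_\beta$. Put
\[
\ell_{ij}=\min\{r_i,c_j\}\quad\mbox{and}\quad s_{ihj}=\min\{r_i,r_h,c_j\}.
\]

\begin{theorem}\label{thm:scaled}
Let $m\le n$, $r_1\ge\cdots\ge r_m\ge1$ and $c_1\ge\cdots\ge c_n\ge1$. Then the Diaconis--Gangolli walk has $\tau\le22\,m^3n^4\ell_{22}^2$.
\end{theorem}

Under these hypotheses every coefficient in the following lemma is at most $44mn^2\ell_{22}^2$, and multiplying by $2B$ gives the theorem.

\begin{lemma}\label{lem:scaled}
Let $m\le n$, let all margins be positive, and suppose that $c_j\le2c_1$ for all $j$. Then for every $f$ on $\Omega$,
\[
\min_{a}\sum_{x\in\Omega}(f(x)-a)^2\le33\,mn^2\sum_{i<h}\sum_{j\ge2}s_{ihj}^2D_{ih}^{1j}(f)+87\,mn\sum_{i<h}\ \sum_{2\le j<k}D_{ih}^{jk}(f).
\]
\end{lemma}

\pf Use the weights $w_{ij}=w^{\delta_{ij}}$ with
\[
\delta_{ij}=\frac1{mr_i^2}+\frac1{nc_j^2}\le1 .
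\]
Then $\delta_{ij}^{-1}\le n\ell_{ij}^2$. On $\Omega$ we have $\sum_{i,j}\delta_{ij}x_{ij}^2\le2$, and so $w\ge e^{-1}$ there. Also $w\le1$ on all tables.

We extend $f$ by routing the surplus ball through column 1. Let $f_1=f$, and for $k\ge2$ let $f_k=T_{1k}f$, a function on $\Omega(\br,\bc+\be_1-\be_k)$. Define $F=f_k$ on the domain of $f_k$ for each $k$. Define $F=T_{j1}f_k$ on $\Omega(\br,\bc+\be_j-\be_k)$ for $j\notin\{1,k\}$, and $F=0$ elsewhere. Taking $t=F(y+E_{i1})$ in $\Gamma_iF(y)$, Theorem \ref{thm:main} yields
\begin{equation}\label{sum.A}
\min_a\sum_{x\in\Omega}(f(x)-a)^2\le e\,n\sum_{k\ge1}\sum_{j\ge2}A_{jk},
\end{equation}
where
\[
A_{jk}=\sum_i\ \sum_{y\in\Omega(\br-\be_i,\bc-\be_k)}\ell_{ij}^2\big(F(y+E_{ij})-F(y+E_{i1})\big)^2 .
\]

If $j\ne k$, the difference here is $T_{j1}f_k(y+E_{ij})-f_k(y+E_{i1})$. Expand it by \eqref{repair}. The coefficients satisfy $\ell_{ij}y_{hj}/(c_j+1)\le\min\{\ell_{ij},y_{hj}\}\le s_{ihj}$, so the Cauchy--Schwarz inequality gives
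\begin{equation}\label{A.off}
A_{jk}\le2m\sum_{i<h}s_{ihj}^2D_{ih}^{1j}(f_k)\quad\mbox{for } j\ne k.
\end{equation}
The factor 2 counts the two orderings of $\{i,h\}$. If $j=k$, the difference is $f(y+E_{ij})-T_{1j}f(y+E_{i1})$. Now the coefficients in \eqref{repair} satisfy $\ell_{ij}y_{h1}/(c_1+1)\le\min\{\ell_{ij},2y_{h1}\}\le2s_{ihj}$, and so
\begin{equation}\label{A.diag}
A_{jj}\le8m\sum_{i<h}s_{ihj}^2D_{ih}^{1j}(f).
\end{equation}

It remains to replace $f_k$ by $f$ in \eqref{A.off} when $1,j,k$ are distinct. Fix $i,h,j,k$, and write
\[
\Delta_l\phi(q)=\phi(q+E_{hl}+E_{ij})-\phi(q+E_{il}+E_{hj}).
\]
Then $D_{ih}^{lj}(\phi)$ is the sum of $(\Delta_l\phi(q))^2$ over the tables $q$ with the appropriate margins. Both $D_{ih}^{1j}(f_k)$ and $D_{ih}^{kj}(f)$ are sums over $q\in\Omega(\br-\be_i-\be_h,\bc-\be_j-\be_k)$. For such $q$, the two tables in $\Delta_1f_k(q)$ share $c_1$ of their $c_1+1$ balls in column 1. Coupling the two picks so that they select the same shared ball whenever possible gives
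\[
\Delta_1f_k(q)=\sum_p\frac{q_{p1}}{c_1+1}\,\Delta_1f(q-E_{p1}+E_{pk})+\frac{\Delta_kf(q)}{c_1+1}.
\]
Consequently
\[
(\Delta_1f_k(q))^2\le2\sum_p\frac{q_{p1}}{c_1+1}\big(\Delta_1f(q-E_{p1}+E_{pk})\big)^2+\frac{2(\Delta_kf(q))^2}{(c_1+1)^2}.
\]
Sum over $q$. A given table $q'=q-E_{p1}+E_{pk}$ has $q'_{+1}=c_1-1$ and $q'_{+k}=c_k$, so the total coefficient it receives in the sum over $p$ is
\[
\sum_{p:\,q'_{pk}\ge1}\frac{q'_{p1}+1}{c_1+1}\le\frac{c_1-1+c_k}{c_1+1}\le3 .
\]
As $s_{ihj}\le2c_1$, we obtain
\begin{equation}\label{commute}
s_{ihj}^2D_{ih}^{1j}(f_k)\le6s_{ihj}^2D_{ih}^{1j}(f)+8D_{ih}^{jk}(f).
\end{equation}
By \eqref{A.off}, \eqref{A.diag} and \eqref{commute},
\[
\sum_{k\ge1}\sum_{j\ge2}A_{jk}\le12mn\sum_{i<h}\sum_{j\ge2}s_{ihj}^2D_{ih}^{1j}(f)+32m\sum_{i<h}\ \sum_{2\le j<k}D_{ih}^{jk}(f).
\]
Insert this in \eqref{sum.A}, and use $12e<33$ and $32e<87$. \bbox

\subsection{The heat-bath chain}

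\begin{theorem}\label{thm:hb}
For all $m,n\ge2$ and all positive margins, the heat-bath chain on $\Omega(\br,\bc)$ has $\tau\le3\cdot10^5\,(mn)^8$.
\end{theorem}

By transposing and relabeling we may assume that $m\le n$, and that $r_1$ and $c_1$ are the largest row and column sums. The lines of a block $\beta$ partition $\Omega$. With $\overline f_L$ the average of $f$ over a line $L$, put
\[
V_\beta=\sum_{L\mbox{\scriptsize\ a line of }\beta}\ \sum_{x\in L}(f(x)-\overline f_L)^2\quad\mbox{and}\quad V=\sum_\beta V_\beta .
\]
For the heat-bath chain the right side of \eqref{def:tau} equals $\tau V/(B|\Omega|)$. The advantage of $V_\beta$ over $D_\beta$ is that it controls jumps of every length. Indeed $x$ and $x+tv_\beta$ lie on the same line, and inserting the line average gives
\begin{equation}\label{jump}
\sum_{x:\ x,\,x+tv_\beta\in\Omega}\big(f(x+tv_\beta)-f(x)\big)^2\le4V_\beta\quad\mbox{for every }t\in\mathbb{Z}.
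\end{equation}

We will average $f$ over a small box, so that a unit difference of the average is a long difference of $f$ divided by its length. This cancels the factors $s_{ihj}^2$ in Lemma \ref{lem:scaled}. Let
\[
\theta=\frac1{16m^2n^2},\qquad v_{ij}=E_{11}+E_{ij}-E_{i1}-E_{1j},\qquad k_{ij}=\lfloor\theta\ell_{ij}\rfloor\qquad(i,j\ge2).
\]
Define a table $b$ by $b_{i1}=\sum_{j\ge2}k_{ij}$ for $i\ge2$, $b_{1j}=\sum_{i\ge2}k_{ij}$ for $j\ge2$, and $b_\alpha=0$ otherwise. The {\em core} is
\[
\Omega^\circ=\{x\in\Omega:\ x_\alpha\ge b_\alpha\mbox{ for all }\alpha\}.
\]
It is chosen so that
\begin{equation}\label{room}
x+\sum_{i,j\ge2}u_{ij}v_{ij}\in\Omega\quad\mbox{for all $x\in\Omega^\circ$ and all integers $0\le u_{ij}\le k_{ij}$.}
\end{equation}
Theorem \ref{thm:hb} follows from two lemmas, one for the core and one for its complement.

\begin{lemma}\label{lem:core}
For every $f$ on $\Omega$ there is a constant $a$ such that
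\[
\sum_{x\in\Omega^\circ}(f(x)-a)^2\le541000\,(mn)^6\,V .
\]
\end{lemma}

\pf The sum of $b$ over row $i$ is at most $mn\theta r_i\le r_i/2$; for $i=1$ this uses that $r_1$ is largest. The same holds for columns. Hence $\Omega^\circ=b+\Omega(\br',\bc')$, where $r_i/2\le r_i'\le r_i$ and $c_j/2\le c_j'\le c_j$. These margins are positive and satisfy $c_j'\le2c_1'$. So Lemma \ref{lem:scaled} holds for functions on $\Omega^\circ$, and we may keep the numbers $s_{ihj}$ of the original margins, which are at least as large as the new ones.

Let $U_{ij}$, $i,j\ge2$, be independent, with $U_{ij}$ uniform on $\{0,\ldots,k_{ij}-1\}$ if $k_{ij}\ge1$ and $U_{ij}=0$ otherwise. Put $U=\sum U_{ij}v_{ij}$ and
\[
\phi(x)=\E f(x+U)\quad\mbox{for }x\in\Omega^\circ,
\]
which is well defined by \eqref{room}. Write $V_{(ij)}$ for $V_\beta$ with $\beta=\{1,i\}\times\{1,j\}$.

For fixed $U$, express $f(x+U)-f(x)$ as a sum of at most $mn$ increments, adding one $U_{ij}v_{ij}$ at a time. By \eqref{room} all the intermediate tables lie in $\Omega$. The Cauchy--Schwarz inequality, \eqref{jump} and Jensen's inequality give
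\begin{equation}\label{close}
\sum_{x\in\Omega^\circ}(\phi(x)-f(x))^2\le4mn\sum_{i,j\ge2}V_{(ij)}\le4mnV .
\end{equation}
Jensen's inequality and \eqref{jump} also give
\begin{equation}\label{crude}
D_\beta(\phi)\le4V_\beta\quad\mbox{for every block }\beta .
\end{equation}

Now let $\beta=\{i,h\}\times\{1,j\}$ with $i<h$, and let $s=s_{ihj}$. If $\theta s<1$, then $s^2D_\beta(\phi)\le4\theta^{-2}V_\beta$ by \eqref{crude}. Suppose that $\theta s\ge1$. For $p\in\{i,h\}\setminus\{1\}$ we then have $k_{pj}\ge\max\{1,\theta s/2\}$. Averaging over $U_{pj}$ telescopes, so that for $x\in\Omega^\circ$, with $U'=U-U_{pj}v_{pj}$,
\[
\E f(x+v_{pj}+U)-\phi(x)=\frac1{k_{pj}}\,\E\big[f(x+U'+k_{pj}v_{pj})-f(x+U')\big].
\]
All these tables lie in $\Omega$ by \eqref{room}. Hence \eqref{jump} gives
\begin{equation}\label{long}
\sum_{x\in\Omega^\circ}\big(\E f(x+v_{pj}+U)-\phi(x)\big)^2\le\frac{16}{\theta^2s^2}\,V_{(pj)} .
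\end{equation}
With the conventions $v_{1j}=0$ and $V_{(1j)}=0$, this also holds for $p=1$.

We may take $v_\beta=v_{ij}-v_{hj}$. If $x$ and $x'=x+v_\beta$ both lie in the core, then $x+v_{ij}=x'+v_{hj}$. Comparing $\phi(x)$ and $\phi(x')$ with the common value $\E f(x+v_{ij}+U)$, and using \eqref{long} twice, we get
\[
s^2D_\beta(\phi)\le32\,\theta^{-2}\big(V_{(ij)}+V_{(hj)}\big).
\]
Each $V_{(pj)}$ occurs here for at most $m-1$ blocks. Summing over both cases,
\[
\sum_{i<h}\sum_{j\ge2}s_{ihj}^2D_{ih}^{1j}(\phi)\le\big(4+32(m-1)\big)\theta^{-2}V\le32m\theta^{-2}V .
\]
By Lemma \ref{lem:scaled} and \eqref{crude}, there is a constant $a$ with
\[
\sum_{x\in\Omega^\circ}(\phi(x)-a)^2\le\big(1056\,m^2n^2\theta^{-2}+348\,mn\big)V .
\]
Together with \eqref{close}, this bounds the sum in the lemma by $(2112\,m^2n^2\theta^{-2}+704\,mn)V$. Finally $\theta^{-2}=256(mn)^4$ and $mn\ge4$. \bbox

\begin{lemma}\label{lem:boundary}
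For every $f$ on $\Omega$ and every constant $a$,
\[
\sum_{x\in\Omega}(f(x)-a)^2\le2\sum_{x\in\Omega^\circ}(f(x)-a)^2+64V .
\]
\end{lemma}

\pf We may assume that $a=0$. Since $\ell_{ij}\le\ell_{i1}$ and $\ell_{ij}\le\ell_{1j}$, we have $b_{i1}\le n\theta\ell_{i1}$ and $b_{1j}\le m\theta\ell_{1j}$. In particular
\begin{equation}\label{b.small}
b_\alpha\le\ell_\alpha/2\ \mbox{ for all $\alpha$}\qquad\mbox{and}\qquad\sum_\alpha b_\alpha/\ell_\alpha\le2mn\theta .
\end{equation}

Fix $\alpha=(i,j)$ and a table $x\in\Omega$ with $x_\alpha<b_\alpha$. For $\beta=\{i,h\}\times\{j,l\}$, the line $L_\beta(x)$ through $x$ has more than $\min\{x_{il},x_{hj}\}$ points. As $\min\{\cdot,t\}$ is subadditive on $[0,\infty)$,
\begin{equation}\label{lines}
\sum_{\beta\ni\alpha}|L_\beta(x)|\ge\min\Big\{\sum_{l\ne j}x_{il},\ \sum_{h\ne i}x_{hj}\Big\}=\ell_\alpha-x_\alpha\ge\ell_\alpha/2 .
\end{equation}
The points of a line $L$ of a block containing $\alpha$ have distinct entries in cell $\alpha$. So $|L|\le\ell_\alpha+1\le2\ell_\alpha$, and at most $b_\alpha$ points of $L$ have $x_\alpha<b_\alpha$. Using \eqref{lines}, and then $|L|\overline f_L^{\,2}\le\sum_{x\in L}f(x)^2$,
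\begin{align*}
\sum_{x:\,x_\alpha<b_\alpha}f(x)^2&\le\frac2{\ell_\alpha}\sum_{\beta\ni\alpha}\ \sum_{L\mbox{\scriptsize\ a line of }\beta}|L|\sum_{x\in L:\,x_\alpha<b_\alpha}\Big(2(f(x)-\overline f_L)^2+2\overline f_L^{\,2}\Big)\\
&\le8\sum_{\beta\ni\alpha}V_\beta+4mn\,\frac{b_\alpha}{\ell_\alpha}\sum_{x\in\Omega}f(x)^2 .
\end{align*}
Sum over $\alpha$. Each block has four cells, so \eqref{b.small} yields
\[
\sum_{x\in\Omega\setminus\Omega^\circ}f(x)^2\le32V+8m^2n^2\theta\sum_{x\in\Omega}f(x)^2=32V+\frac12\sum_{x\in\Omega}f(x)^2 .
\]
Add the sum over $\Omega^\circ$ to both sides and rearrange. \bbox

\noindent{\it Proof of Theorem \ref{thm:hb}:} By Lemmas \ref{lem:core} and \ref{lem:boundary}, the uniform law on $\Omega$ satisfies $|\Omega|\,\Var f\le1.1\cdot10^6(mn)^6V$. Hence $\tau\le1.1\cdot10^6(mn)^6B$, and $B\le(mn)^2/4$. \bbox

\section{Comparisons}\label{sec:comp}

\subsection{Bounded dimensions}

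For the walk, Diaconis and Saloff-Coste \cite{DS95} obtained mixing in order $N^2$ steps when $m$ and $n$ are fixed, and Hernek \cite{He98} gave a bound polynomial in $n$ and $N$ when $m=2$. Theorem \ref{thm:walk} has the same quadratic dependence on $N$ for the relaxation time, and is also quadratic in each dimension.

For the heat-bath chain, the bound of \cite{CDGJM} is a polynomial whose degree grows with $m$. In Theorem \ref{thm:hb} the degree is fixed, and the bound on $\tau$ does not involve the margins. When $m=2$, the path coupling bound of \cite{DG00}, of order $n^2\log N$, is better than ours. We do not expect the exponent 8 to be optimal.

\subsection{Restricted margins}

Other approaches allow both dimensions to grow but restrict the margins. Chung, Graham and Yau \cite{CGY96} analyzed a modified walk when all margins are large. Dyer, Kannan and Mount \cite{DKM97} sampled from a convex body and rounded, which works when the $r_i$ and $c_j$ are at least of order $n^2m$ and $m^2n$. Morris \cite{Mo02} lowered these thresholds to $n^{3/2}m\log m$ and $m^{3/2}n\log n$. Barvinok, Luria, Samorodnitsky and Yong \cite{BLSY} gave a quasi-polynomial counting algorithm for smooth margins, and Arman, Gao and Wormald \cite{AGW} an exact sampler for sparse tables.

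Theorem \ref{thm:hb} needs no such assumption, and allows bounded and exponentially large margins in the same table. It gives in particular a polynomial time almost uniform sampler.  We make no claim of priority for the existence of some such sampler; our claim concerns the two classical chains.

\subsection{Bochner identities and defects}

Passing from $\|HF\|^2\ge\lambda\langle HF,F\rangle$ to a spectral gap, after discarding a nonnegative term built from second differences, is the method of \cite{BCDP}. With one row and no column weights, Proposition \ref{prop:soft} is a bound of the type proved there for zero-range processes with strictly increasing rates. Positive definiteness of an interaction was used in a similar way for continuum birth and death dynamics by Kondratiev, Kuna and Ohlerich \cite{KKO}. In our setting the gap $\lambda$ vanishes as the column constraints become exact, but so does the weight of a missing ball. Theorem \ref{thm:main} holds because the two vanish at the same rate.

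Enlarging the state space by configurations with one pair of defects goes back to Broder \cite{Br86} and Jerrum and Sinclair \cite{JS89}. Treating a core and a boundary layer separately is familiar from the analysis of coordinate hit-and-run on convex bodies \cite{LV21,NS22}.

\appendix
\section{Approximate counting}\label{sec:count}

For completeness we indicate the usual self-reduction from counting to sampling, which is again a threshold coupling. If $X$ is uniform on $\Omega(\br,\bc)$, then adding $t$ balls to cell $(i,j)$ shows that
\[
P(X_{ij}\ge t)=\frac{|\Omega(\br-t\be_i,\bc-t\be_j)|}{|\Omega(\br,\bc)|}.
\]
Take $t=\lceil N/(mn)\rceil$. Every table has an entry of size at least $t$, so this probability is at least $1/(mn)$ for some cell. Polynomially many samples suffice, with high probability, to find a cell where it is at least $1/(2mn)$ and to estimate it to any inverse polynomial relative accuracy.

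Repeat with the reduced margins, deleting empty rows and columns. Each stage multiplies the total by at most $1-1/(mn)$. After at most $mn\log N+1$ stages we reach margins with at most one row or at most one column, which admit exactly one table. Theorem \ref{thm:hb} therefore yields a fully polynomial randomized approximation scheme for $|\Omega(\br,\bc)|$, with the margins written in binary.

\end{document}
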